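\documentclass[11pt,letterpaper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bd}{\partial}
\newcommand{\id}{\mathrm{id}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\set}[1]{\left\{#1\right\}}

\title{Every open contact manifold is orderable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper proves that the Eliashberg--Polterovich relation is a partial order on the identity component of the group of compactly supported contactomorphisms of any connected non-compact contact manifold. No filling or tightness is assumed. The reason is a unique continuation property: the points left at rest by a non-constant non-negative loop form a set of codimension at least two. Similar statements hold for loops of Legendrians and of Hamiltonian diffeomorphisms. We also show that orderability survives $C^{0}$ limits, so that there are no non-constant non-negative loops of contact homeomorphisms supported in a proper compact subset.
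\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Our aim is to settle the orderability problem of Eliashberg and Polterovich \cite{EP} for all non-compact contact manifolds.

Here is the set-up. Throughout, $(Y,\xi)$ is a connected cooriented contact manifold without boundary, of dimension $2n+1\ge 3$, and $\alpha$ is a contact form compatible with the coorientation. A contact isotopy $\varphi_{t}$, with $t\in [0,1]$ and $\varphi_{0}=\id$, is generated by a vector field $X_{t}$ and has contact Hamiltonian $h_{t}=\alpha(X_{t})$. It is \emph{non-negative} if $h_{t}\ge 0$, and it is a \emph{loop} if $\varphi_{1}=\id$.

Let $\G$ be the group of time-one maps of compactly supported contact isotopies, and let $\widetilde{\G}$ be its universal cover. In either group, write $\psi_{0}\preceq \psi_{1}$ if $\psi_{1}\psi_{0}^{-1}$ is represented by a compactly supported non-negative isotopy. This relation is reflexive, transitive and bi-invariant. One calls $Y$ \emph{orderable} if it is antisymmetric on $\widetilde{\G}$, and \emph{strongly orderable} if it is antisymmetric on $\G$.

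For closed manifolds the answer depends delicately on $Y$: the standard $\R P^{2n+1}$ is orderable, while its double cover is not \cite{EP,EKP}. For non-compact manifolds the answer was known in special cases, by means of generating functions and holomorphic curves; see \S\ref{sec:comparison}. Our main result shows that it does not depend on $Y$ at all.

\begin{theorem}\label{theorem:main}
If $Y$ is non-compact, then every compactly supported non-negative loop of contactomorphisms of $Y$ is constant. Consequently $\preceq$ is a partial order on both $\G$ and $\widetilde{\G}$.
\end{theorem}

The theorem applies to open overtwisted manifolds, and to the complement of a single point in any closed contact manifold. This includes punctured copies of the non-orderable manifolds of \cite{EKP,HS}, and of the non-orderable overtwisted sphere of \cite{Hed}.

The idea is to look at a point on the frontier of the support. Near such a point the whole loop is $C^{1}$-close to the identity, however large it may be elsewhere. A small Legendrian disk therefore remains the $1$-jet of a function $f_{t}$. This function is non-decreasing in $t$ and returns to its initial value, so it does not change. Hence the support has no frontier.

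The same idea yields a sharper statement, in which one point replaces the complement of the support. Define the \emph{stationary set} of a loop by:
\begin{equation*}
Z=\set{x\in Y:\varphi_{t}(x)=x\text{ for all }t}.
\end{equation*}
If the loop is non-negative and $x\in Z$, then the restrictions $d\varphi_{t}|_{\xi_{x}}$ form a loop of linear symplectic maps; see \S\ref{sec:linearization}. Let $m(x)\in \Z$ be its Maslov index, normalized so that a full counterclockwise turn of one complex coordinate has index $1$.

\begin{theorem}\label{theorem:stationary}
Let $\varphi_{t}$ be a non-constant non-negative loop of contactomorphisms of $Y$, with no condition on its support, and let $x\in Z$. Then:
\begin{enumerate}
\item\label{item:index} $m(x)\ge 1$,
\item\label{item:codim} near $x$, the set $Z$ is contained in a contact submanifold of codimension two.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
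The stationary set of a compactly supported loop has non-empty interior. By either part of Theorem \ref{theorem:stationary}, the loop is constant if it is non-negative.

Now suppose that $\psi$ and $\psi^{-1}$ are represented by non-negative isotopies $\varphi_{t}$ and $\varphi_{t}'$. Write $\varphi_{t}^{*}\alpha=e^{g_{t}}\alpha$. The product $\varphi_{t}\varphi_{t}'$ is a compactly supported loop with contact Hamiltonian:
\begin{equation*}
h_{t}+(e^{g_{t}}h_{t}')\circ \varphi_{t}^{-1}\ge 0.
\end{equation*}
The loop is constant, so both summands vanish and $\psi$ is the identity.
\end{proof}

\subsection{Examples}
\label{sec:examples}

Give $\R\times \C^{n}$ the form $dz+\lambda$, where $\lambda$ is the radial Liouville form, and let $w_{1},\dots,w_{n}$ be the complex coordinates. The Hamiltonian $h=\pi|w_{1}|^{2}$ generates a non-negative loop which rotates $w_{1}$ once. Its stationary set is the contact submanifold $\set{w_{1}=0}$, along which $m=1$. Thus both parts of Theorem \ref{theorem:stationary} are sharp, and the support condition in Theorem \ref{theorem:main} cannot be dropped.

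Rotating one coordinate of the standard sphere gives a similar example on a closed manifold. The contractible loops on the sphere behave differently.

\begin{cor}
Suppose $c_{1}(\xi)$ vanishes on $\pi_{2}(Y)$. Then a non-constant contractible non-negative loop has no stationary points.
\end{cor}
\begin{proof}
Let $\Phi_{\zeta}$, $\zeta\in D^{2}$, be a disk of contactomorphisms bounding the loop, and suppose $x\in Z$. The map $\zeta\mapsto \Phi_{\zeta}(x)$ defines a sphere in $Y$. The derivatives $d\Phi_{\zeta}$ trivialize the pullback of $\xi$ over $D^{2}$ as a conformally symplectic bundle, and the resulting clutching function is $d\varphi_{t}|_{\xi_{x}}$. Hence $\pm m(x)$ is the Chern number of this sphere, which is zero. This contradicts Theorem \ref{theorem:stationary}.
\end{proof}

\subsection{Non-compact Legendrians}
\label{sec:intro-legendrian}

Theorem \ref{theorem:stationary} is deduced from a statement about Legendrians; the terms used here are defined in \S\ref{sec:legendrian-definitions}.

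\begin{theorem}\label{theorem:legendrian}
Let $\Lambda_{t}$ be a proper non-negative loop of connected Legendrians, and suppose that a point $y$ lies on every $\Lambda_{t}$. Then the loop of Lagrangian subspaces $T_{y}\Lambda_{t}\subset \xi_{y}$ has non-negative Maslov index. The index is zero if and only if $\Lambda_{t}$ is independent of $t$.
\end{theorem}

In particular, a connected, non-compact, properly embedded Legendrian admits no non-constant compactly supported non-negative loop. This is true even if it is loose, whereas every closed loose Legendrian lies on a contractible positive loop \cite{Liu}.

\subsection{Sandon-type norms}
\label{sec:norms}

Suppose that $Y$ is non-compact and that the Reeb flow $e_{t}$ of $\alpha$ is a $1$-periodic circle action. An example is $W\times \R/\Z$ for an arbitrary connected exact symplectic manifold $W$. Fraser, Polterovich and Rosen \cite[\S2]{FPR} consider the group $\G_{e}$ generated by $\G$ and the maps $e_{t}$. On its universal cover they define:
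\begin{equation*}
\nu(\psi)=\min\set{k\in \Z_{\ge 0}:e^{-k}\preceq \psi\preceq e^{k}},
\end{equation*}
where $e$ is the class of the Reeb loop. They show that $\nu$ is a conjugation-invariant pseudo-norm, and that it is non-degenerate precisely when every contractible non-negative loop in $\G_{e}$ is constant. They verify this under a stable intersection hypothesis, which we can now remove.

\begin{cor}
For every non-compact $Y$ with $1$-periodic Reeb flow, $\nu$ is a norm.
\end{cor}
\begin{proof}
Outside a compact set, the Hamiltonian of a loop in $\G_{e}$ is a function $c(t)$ of time alone. If the loop is contractible then $\int_{0}^{1}c(t)\,dt=0$. If it is also non-negative then $c=0$, and Theorem \ref{theorem:main} applies.
\end{proof}

\subsection{Hamiltonian loops}
\label{sec:intro-hamiltonian}

The argument is local, so it also works on symplectic manifolds which have no prequantization.

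\begin{theorem}\label{theorem:hamiltonian}
Let $H_{t}\ge 0$ generate a loop of Hamiltonian diffeomorphisms of a connected symplectic manifold. If there is a non-empty open set on which every $H_{t}$ vanishes, then $H=0$.
\end{theorem}

The content of this statement is that the loop may be non-contractible. For contractible compactly supported loops on an open manifold it follows at once from the Calabi homomorphism.

\subsection{Loops of contact homeomorphisms}
\label{sec:intro-c0}

The sketch above uses derivatives, and one may suspect that Theorem \ref{theorem:main} is an artifact of smoothness. Our last result shows that a modulus of continuity is enough.

\begin{theorem}\label{theorem:c0}
Let $K\subset Y$ be compact, with $K\ne Y$, and let $\varphi^{k}_{t}$ be a sequence of non-negative contact isotopies supported in $K$. Suppose that:
\begin{enumerate}
\item the maps $\varphi_{t}^{k}$ and their inverses, for all $k$ and $t$, form an equicontinuous family,
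\item $\varphi_{1}^{k}$ converges uniformly to the identity.
\end{enumerate}
Then $\varphi^{k}_{t}$ converges to the identity uniformly on $[0,1]\times Y$.
\end{theorem}

Hypothesis (1) holds whenever the isotopies converge uniformly to an isotopy of homeomorphisms. Therefore a loop of homeomorphisms which is a uniform limit of non-negative contact isotopies supported in $K$ is constant. The approximating isotopies need not be loops, and nothing is assumed about their Hamiltonians beyond the sign. Taking a constant sequence gives a second proof of Theorem \ref{theorem:main}.

\subsection{Comparison with earlier work}
\label{sec:comparison}

\subsubsection{Known cases}

Theorem \ref{theorem:main} is due to Bhupal \cite{Bhu} for the standard $\R^{2n+1}$ and to Sandon \cite{San} for $\R^{2n}\times S^{1}$. Results for jet spaces and for $T^{*}N\times S^{1}$ are in \cite{CFP,CN,Zap}. For prequantizations see also \cite{AM,FPR}, and for a recent survey see \cite{Ulj}.

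These works construct global invariants, which prove much more than orderability; for instance, they give non-squeezing theorems and unbounded norms. Our argument gives no such invariants, and it does not decide which closed manifolds are orderable. We also do not know whether hypothesis (1) can be removed from Theorem \ref{theorem:c0}.

\subsubsection{Small loops}

It is well known that a positive loop cannot be small. Casals, Presas and Sandon \cite{CPS} note that there are no positive loops with $C^{1}$-small Hamiltonian, and the absence of small positive loops of Legendrians is used by Dimitroglou Rizell and Sullivan \cite{DRS} to study $C^{0}$ limits. Lemma \ref{lemma:local} below is a local form of this familiar observation. What we add is that smallness holds automatically near a stationary point of index zero, and then propagates over the whole manifold.

The model for such a statement is Newman's theorem \cite{New}: a periodic homeomorphism of a connected manifold which fixes an open set pointwise is the identity.

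The proofs of Theorems \ref{theorem:main}, \ref{theorem:stationary}, \ref{theorem:legendrian} and \ref{theorem:hamiltonian} are elementary. Theorem \ref{theorem:c0} also uses the standard spectral invariant of Legendrians in a jet space, recalled in \S\ref{sec:spectral}.

\section{Non-negative loops of Legendrians}
\label{sec:legendrians}

This section proves Theorem \ref{theorem:legendrian}. The key step is \S\ref{sec:flat}, which treats the case of a tangent plane that does not move.

\subsection{Definitions}
\label{sec:legendrian-definitions}

A \emph{Legendrian isotopy} is a smooth family of Legendrian embeddings $j_{t}:\Lambda\to Y$, $t\in [0,1]$, such that:
\begin{equation*}
J:[0,1]\times \Lambda\to [0,1]\times Y,\qquad J(t,x)=(t,j_{t}(x))
\end{equation*}
is an embedding. It is \emph{proper} if $J$ is proper. We write $\Lambda_{t}=j_{t}(\Lambda)$, and speak of a \emph{loop} if $\Lambda_{1}=\Lambda_{0}$.

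The \emph{speed} of the isotopy is $a_{t}=\alpha(\bd_{t}j_{t})$. A change of parametrization alters $\bd_{t}j_{t}$ by a vector tangent to $\Lambda_{t}$. Hence the speed, viewed as a function on $\Lambda_{t}$, can be computed in any local parametrization. The isotopy is \emph{non-negative} if $a_{t}\ge 0$.

\subsection{Flat points}
\label{sec:flat}

Call a point $y$ \emph{flat} if $y\in \Lambda_{t}$ and $T_{y}\Lambda_{t}=T_{y}\Lambda_{0}$ for all $t$.

\subsubsection{The local statement}

\begin{lemma}\label{lemma:local}
The flat points of a non-negative loop of Legendrians form an open subset of $\Lambda_{0}$.
\end{lemma}
\begin{proof}
Let $y$ be flat. Choose a chart $C$ centered at $y$, with coordinates $(q,p,z)$, in which:
\begin{equation*}
\alpha=e^{r}(dz-p\,dq)\quad\text{and}\quad \Lambda_{0}\cap C=\set{p=0,\ z=0}
\end{equation*}
for some function $r$. Let $\mathcal{L}$ be the part of the image of $J$ lying in $[0,1]\times C$, and consider:
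\begin{equation*}
\pi:\mathcal{L}\to [0,1]\times \R^{n},\qquad \pi(t,q,p,z)=(t,q).
\end{equation*}
The segment $[0,1]\times \set{y}$ lies in $\mathcal{L}$. Along it, the tangent space of $\mathcal{L}$ is spanned by $\bd_{t}$ and the $q$-plane, because $y$ is flat. Thus $\pi$ is a local diffeomorphism along the segment, and it is injective on the segment. Since the segment is compact, $\pi$ maps a neighborhood of it in $\mathcal{L}$ diffeomorphically onto $[0,1]\times B$, where $B$ is a ball around $0$.

The time-$t$ slice of this neighborhood is an open subset of $\Lambda_{t}$ and a Legendrian graph over $B$. It therefore has the form:
\begin{equation*}
\set{(q,df_{t}(q),f_{t}(q)):q\in B},
\end{equation*}
with $f$ smooth on $[0,1]\times B$. In the parametrization by $q$ the speed is $e^{r}\bd_{t}f_{t}$, so $\bd_{t}f_{t}\ge 0$. On the other hand $f_{0}=f_{1}=0$, since $\Lambda_{1}=\Lambda_{0}$. Hence $f_{t}=0$ for all $t$, and every point $(q,0,0)$ with $q\in B$ is flat.
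\end{proof}

\subsubsection{The global statement}

\begin{lemma}\label{lemma:global}
A proper non-negative loop of connected Legendrians which has a flat point is constant.
\end{lemma}
\begin{proof}
Each $\Lambda_{t}$ is a closed subset and an embedded submanifold of $Y$. A limit of flat points thus lies on each $\Lambda_{t}$, and it is flat by the continuity of tangent planes. So the set of flat points is closed in $\Lambda_{0}$. It is open by Lemma \ref{lemma:local}, and hence equals $\Lambda_{0}$. It follows that $\Lambda_{0}$ is an open and closed subset of the connected manifold $\Lambda_{t}$, so $\Lambda_{t}=\Lambda_{0}$.
\end{proof}

\subsection{The Maslov index}
\label{sec:maslov}

\subsubsection{Loops of Lagrangian subspaces}

We recall a standard fact. A path of Lagrangian subspaces $L_{t}$ in a symplectic vector space $(E,\omega)$ is \emph{non-negative} if $\omega(v_{t},\dot{v}_{t})\ge 0$ for every smooth section $v_{t}\in L_{t}$. The value of this expression at a given time depends only on the vector $v_{t}$ at that time, since $L_{t}$ is Lagrangian.

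\begin{lemma}\label{lemma:linear}
A non-negative loop of Lagrangian subspaces has non-negative Maslov index, and the index is zero only for the constant loop.
\end{lemma}
\begin{proof}
Identify $E$ with $\C^{d}$ and write $L_{t}=U_{t}\R^{d}$ for a smooth path of unitary matrices. Then $U_{t}^{-1}\dot{U}_{t}=T_{t}+iS_{t}$, where $T_{t}$ is real antisymmetric and $S_{t}$ is real symmetric. For $u\in \R^{d}$ we have $\omega(U_{t}u,\dot{U}_{t}u)=u\cdot S_{t}u$, so $S_{t}\ge 0$. The Maslov index is the degree of $\det(U_{t})^{2}$, namely:
\begin{equation*}
\frac{1}{\pi}\int_{0}^{1}\mathrm{tr}(S_{t})\,dt\ge 0.
\end{equation*}
If it vanishes then $S_{t}=0$ for all $t$, so $U_{t}\in U_{0}\cdot O(d)$ and $L_{t}=L_{0}$.
\end{proof}

\subsubsection{Proof of Theorem \ref{theorem:legendrian}}

\begin{proof}
The points $j_{t}^{-1}(y)$ form a smooth path in $\Lambda$. After reparametrizing by a compactly supported isotopy of $\Lambda$, we may assume $j_{t}(x)=y$ for some fixed $x$. Then $\bd_{t}j_{t}$ vanishes at $x$, so $x$ is a minimum of the speed $a_{t}$.

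Viewing $j$ as a map on $[0,1]\times \Lambda$, we have $j^{*}\alpha=a\,dt$. Taking the exterior derivative gives:
\begin{equation*}
d\alpha(dj_{t}(w),\bd_{t}j_{t})=da_{t}(w)\quad\text{for all }w\in T\Lambda.
\end{equation*}
Fix $w\in T_{x}\Lambda$ and put $v_{t}=dj_{t}(w)\in \xi_{y}$. Differentiate the last equation at $x$ in the direction $w$. Because $\bd_{t}j_{t}$ and $da_{t}$ vanish at $x$, the result is:
\begin{equation*}
d\alpha(v_{t},\dot{v}_{t})=\mathrm{Hess}_{x}(a_{t})(w,w)\ge 0.
\end{equation*}
Thus $T_{y}\Lambda_{t}$ is a non-negative loop in $(\xi_{y},d\alpha)$. By Lemma \ref{lemma:linear} its index is non-negative. If the index is zero then $y$ is flat, and Lemma \ref{lemma:global} shows that $\Lambda_{t}$ is constant. The converse is clear.
\end{proof}

\section{The stationary set of a non-negative loop}
\label{sec:stationary}

Here we prove Theorems \ref{theorem:stationary} and \ref{theorem:hamiltonian} by passing to Legendrian graphs. Until \S\ref{sec:hamiltonian}, $\varphi_{t}$ is a non-negative loop of contactomorphisms. With $R$ the Reeb vector field and $\varphi_{t}^{*}\alpha=e^{g_{t}}\alpha$, we have:
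\begin{equation}\label{eq:contact}
\begin{gathered}
\alpha(X_{t})=h_{t},\qquad d\alpha(X_{t},-)=dh_{t}(R)\alpha-dh_{t},\\
\bd_{t}g_{t}=dh_{t}(R)\circ \varphi_{t}.
\end{gathered}
\end{equation}

\subsection{Linearization at a stationary point}
\label{sec:linearization}

Let $x\in Z$. Then $X_{t}(x)=0$, so $h_{t}(x)=0$ and $x$ is a minimum of $h_{t}$. Hence $dh_{t}$ vanishes at $x$, and $g_{t}(x)=0$ by \eqref{eq:contact}. The Hessian $Q_{t}$ of $h_{t}$ at $x$ is a positive semi-definite form on $T_{x}Y$.

Let $D_{t}$ be the linearization of $X_{t}$ at $x$, and let $\omega$ be the restriction of $d\alpha$ to $\xi_{x}$. Differentiating \eqref{eq:contact} at $x$ shows that $D_{t}$ takes values in $\xi_{x}$, and that:
\begin{equation}\label{eq:linearization}
\omega(D_{t}v,w)=-Q_{t}(v,w)\quad\text{for }v\in T_{x}Y\text{ and }w\in \xi_{x}.
\end{equation}
Write $B_{t}$ and $A_{t}$ for the restrictions of $D_{t}$ and $d\varphi_{t}$ to $\xi_{x}$. Then $A_{t}$ is a loop of symplectic maps, and $\dot{A}_{t}=B_{t}A_{t}$.

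\subsection{Positivity of the index}
\label{sec:index}

\subsubsection{The linear loop}

The graphs of $A_{t}$ form a loop of Lagrangian subspaces of $(\xi_{x}\oplus \xi_{x},-\omega\oplus \omega)$, with Maslov index $2m(x)$. This loop is non-negative, because \eqref{eq:linearization} gives:
\begin{equation*}
\omega(A_{t}v,\dot{A}_{t}v)=Q_{t}(A_{t}v,A_{t}v)\ge 0.
\end{equation*}
By Lemma \ref{lemma:linear} we have $m(x)\ge 0$, and $m(x)=0$ only if $B_{t}=0$ for all $t$.

\subsubsection{The Reeb direction}

Suppose $m(x)=0$. Then $Q_{t}$ vanishes on $\xi_{x}$. Being semi-definite, it has $\xi_{x}$ in its kernel, so:
\begin{equation*}
Q_{t}=c_{t}\,\alpha\otimes \alpha\quad\text{with }c_{t}\ge 0.
\end{equation*}
It follows from \eqref{eq:linearization} that $D_{t}=0$, and hence $d\varphi_{t}=\id$ on all of $T_{x}Y$. Differentiating the last equation of \eqref{eq:contact} at $x$ now gives:
\begin{equation*}
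\bd_{t}(dg_{t})_{x}=Q_{t}(R,-)=c_{t}\alpha_{x}.
\end{equation*}
Since $g_{0}=g_{1}=0$ and $c_{t}\ge 0$, we get $c_{t}=0$ for all $t$. Therefore $dg_{t}$ vanishes at $x$ for all $t$.

\subsubsection{Proof of part \eqref{item:index} of Theorem \ref{theorem:stationary}}

\begin{proof}
Give $Y\times Y\times \R$ the contact form $\alpha_{2}-e^{u}\alpha_{1}$, where $\alpha_{i}$ is pulled back from the $i$th factor and $u$ is the coordinate on $\R$. The maps:
\begin{equation*}
j_{t}(w)=(w,\varphi_{t}(w),g_{t}(w))
\end{equation*}
form a proper loop of connected Legendrians, whose speed is $h_{t}\circ \varphi_{t}\ge 0$.

We have seen that $m(x)\ge 0$. If $m(x)=0$, then at the point $x$ we have $d\varphi_{t}=\id$, $g_{t}=0$ and $dg_{t}=0$, for all $t$. This says that $(x,x,0)$ is flat. By Lemma \ref{lemma:global} the graph of $\varphi_{t}$ is independent of $t$, contrary to assumption.
\end{proof}

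\subsection{The codimension of the stationary set}
\label{sec:codimension}

We now prove part \eqref{item:codim} of Theorem \ref{theorem:stationary}. The point is that the average Hamiltonian vanishes on $Z$, while its Hessian cannot be too degenerate.

\begin{proof}
Let $H$, $Q$ and $B$ be the integrals of $h_{t}$, $Q_{t}$ and $B_{t}$ over $t\in [0,1]$, and let $N\subset \xi_{x}$ be the kernel of $B$. If $v\in N$ then $Q(v,v)=0$. By semi-definiteness, $v$ lies in the kernel of every $Q_{t}$. Using \eqref{eq:linearization}, we see that:
\begin{enumerate}[label=(\roman*)]
\item every $B_{t}$ vanishes on $N$,
\item every $B_{t}$ takes values in the symplectic complement $N^{\omega}$.
\end{enumerate}
A dimension count then shows that the image of $B$ equals $N^{\omega}$.

We claim that $N^{\omega}$ is not isotropic. Otherwise $N^{\omega}\subset N$, so $B_{t}B_{s}=0$ for all $s$ and $t$, and:
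\begin{equation*}
A_{t}=\id+\int_{0}^{t}B_{s}\,ds.
\end{equation*}
Since $A_{1}=\id$, this gives $B=0$. Then $N=\xi_{x}$, and $B_{t}=0$ for all $t$ by (i). This contradicts $m(x)\ge 1$.

Choose $v_{1},v_{2}\in \xi_{x}$ with $\omega(Bv_{1},Bv_{2})\ne 0$. Extend them to vector fields $V_{1},V_{2}$ and put $F_{i}=dH(V_{i})$. Every point of $Z$ is a minimum of $H$, so:
\begin{equation*}
Z\subset S:=\set{F_{1}=F_{2}=0}.
\end{equation*}
The restriction of $dF_{i}$ to $\xi_{x}$ is $Q(v_{i},-)=-\omega(Bv_{i},-)$, and these two functionals are independent. Hence, near $x$, the set $S$ is a submanifold of codimension two transverse to $\xi$. Moreover $T_{x}S\cap \xi_{x}$ is the symplectic complement of the symplectic plane spanned by $Bv_{1}$ and $Bv_{2}$. Thus $S$ is a contact submanifold near $x$.
\end{proof}

\subsection{The Hamiltonian case}
\label{sec:hamiltonian}

We prove Theorem \ref{theorem:hamiltonian}. Let $\varphi_{t}$ be the loop and $X_{t}$ its generator, with $\omega(X_{t},-)=-dH_{t}$.

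\begin{proof}
Let $O$ be the interior of the set on which every $H_{t}$ vanishes. It is non-empty, so it suffices to show that it is closed. Let $x$ lie in the closure of $O$. By continuity $\varphi_{t}(x)=x$, and at this point $d\varphi_{t}=\id$ and $H_{t}=0$.

Choose a ball $B$ around $x$, a primitive $\lambda$ of $\omega$ on $B$, and a smaller ball $B'$ around $x$ with $\varphi_{t}(B')\subset B$ for all $t$. For $w\in B'$ define:
\begin{equation*}
s_{t}(w)=\int_{0}^{t}\big(H_{\tau}-\lambda(X_{\tau})\big)(\varphi_{\tau}(w))\,d\tau.
\end{equation*}
Cartan's formula gives $ds_{t}=\lambda-\varphi_{t}^{*}\lambda$. Hence $j_{t}(w)=(w,\varphi_{t}(w),s_{t}(w))$ is a Legendrian isotopy in $B\times B\times \R$ for the form $dz+\lambda_{2}-\lambda_{1}$. Its speed is $H_{t}\circ \varphi_{t}\ge 0$.

Both $s_{t}$ and $ds_{t}$ vanish at $x$. Since $ds_{1}=0$ on $B'$, it follows that $s_{1}=0$. So $j_{t}$ is a loop, and $(x,x,0)$ is a flat point. By Lemma \ref{lemma:local}, every $w$ near $x$ satisfies $\varphi_{t}(w)=w$ and $s_{t}(w)=0$ for all $t$. Then $X_{t}(w)=0$ and $H_{t}(w)=\bd_{t}s_{t}(w)=0$. Thus $x\in O$.
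\end{proof}

\section{Stability under uniform limits}
\label{sec:c0}

It remains to prove Theorem \ref{theorem:c0}. Without control on derivatives, a Legendrian need not remain a graph, and the function $f_{t}$ of Lemma \ref{lemma:local} is replaced by a spectral invariant. This requires a closed Legendrian, so we propagate the information by sliding a Legendrian sphere through $Y$.

\subsection{The spectral invariant of a Legendrian in a jet space}
\label{sec:spectral}

Let $\Lambda$ be a closed connected manifold, and give $J^{1}\Lambda=T^{*}\Lambda\times \R$ the form $dz-p\,dq$. For a closed Legendrian $L\subset J^{1}\Lambda$ put:
\begin{equation*}
\Spec(L)=\set{z:(q,0,z)\in L\text{ for some }q}.
\end{equation*}
This set consists of critical values of $z|_{L}$, so it has measure zero by Sard's theorem. For a smooth function $b$ on $\Lambda$, let $L+b$ be the image of $L$ under the map:
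\begin{equation*}
(q,p,z)\mapsto (q,p+db(q),z+b(q)),
\end{equation*}
which preserves the contact form.

We use the following result from the theory of generating functions quadratic at infinity; see \cite{CN,CFP,Zap}. The number $c(L)$ is the minimax value associated with the fundamental class of $\Lambda$, with $\Z/2$ coefficients.

\begin{theorem}\label{theorem:spectral}
To each Legendrian $L\subset J^{1}\Lambda$ which is Legendrian isotopic to the zero section one can assign a number $c(L)$, so that:
\begin{enumerate}
\item $c(j^{1}f)=\max f$ for every smooth function $f$,
\item $c(L)\in \Spec(L)$,
\item $c(L_{t})$ is continuous along any Legendrian isotopy, and non-decreasing along any non-negative one.
\end{enumerate}
\end{theorem}

\subsection{Isotopies which almost close up}
\label{sec:almost}

\begin{lemma}\label{lemma:almost}
Let $L^{k}_{t}$ be a sequence of non-negative Legendrian isotopies in $J^{1}\Lambda$ starting at the zero section, and suppose that:
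\begin{equation*}
\epsilon_{k}:=\max_{L^{k}_{1}}z\to 0.
\end{equation*}
Then, for any times $t_{k}\in [0,1]$, each neighborhood of each point of the zero section meets $L^{k}_{t_{k}}$ for all large $k$.
\end{lemma}
\begin{proof}
Abbreviate $L^{k}=L^{k}_{t_{k}}$. For any function $b$, the isotopy $L^{k}_{t}+b$ is non-negative and starts at $j^{1}b$. Theorem \ref{theorem:spectral} therefore gives:
\begin{equation}\label{eq:sandwich}
\max b\le c(L^{k}+b)\le c(L^{k}_{1}+b)\le \max b+\epsilon_{k}.
\end{equation}
The last inequality holds because $c$ is the $z$-coordinate of some point of the Legendrian.

Let $U$ be a neighborhood of $(q_{0},0,0)$. Choose a non-zero function $b\ge 0$ supported near $q_{0}$, and put $\beta=\max b$. By shrinking the support and then multiplying $b$ by a small constant, we can arrange that:
\begin{equation}\label{eq:inside}
(q,-s\,db(q),z)\in U\quad\text{for }q\in \mathrm{supp}(b),\ s\in [0,1],\ z\in [0,2\beta].
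\end{equation}
Suppose that $\epsilon_{k}<\beta$ and that $L^{k}$ misses $U$; we derive a contradiction.

Consider the continuous function $\gamma(s)=c(L^{k}+sb)$ on $[0,1]$. By \eqref{eq:sandwich} we have $s\beta\le \gamma(s)\le s\beta+\epsilon_{k}$. Since $\gamma(s)\in \Spec(L^{k}+sb)$, there is a point $(q,p,z)\in L^{k}$ with:
\begin{equation*}
p=-s\,db(q)\quad\text{and}\quad z=\gamma(s)-sb(q)\in [0,2\beta].
\end{equation*}
This point is not in $U$, so \eqref{eq:inside} forces $q\notin \mathrm{supp}(b)$. Hence $p=0$ and $z=\gamma(s)$, which means $\gamma(s)\in \Spec(L^{k})$.

The spectrum contains no interval, so $\gamma$ is constant. This is impossible, as $\gamma(0)\le \epsilon_{k}<\beta\le \gamma(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{theorem:c0}}
\label{sec:proof-c0}

\subsubsection{The set of limits}

Let $\mathcal{A}$ be the set of uniform limits of sequences $\varphi^{k_{i}}_{t_{i}}$ with $k_{i}\to \infty$. By the Arzel\`a--Ascoli theorem, every such sequence has a subsequence which converges uniformly together with its inverses. So the elements of $\mathcal{A}$ are homeomorphisms, and it suffices to prove that $\mathcal{A}=\set{\id}$.

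Let $Z$ now denote the set of points fixed by every element of $\mathcal{A}$. It is closed and contains $Y\setminus K$.

\begin{lemma}\label{lemma:spread}
If $Z$ contains a closed connected Legendrian $\Lambda$, then it contains a neighborhood of $\Lambda$.
\end{lemma}

\subsubsection{Sliding a Legendrian sphere}

We first explain why the lemma implies the theorem. Pick a Legendrian sphere $\Lambda$ in a Darboux chart inside $Y\setminus K$, and let $x\in Y$. Since $Y$ is connected, there is a contact isotopy $\theta_{s}$ such that $x\in \theta_{1}(\Lambda)$. The set:
\begin{equation*}
\set{s\in [0,1]:\theta_{s}(\Lambda)\subset Z}
\end{equation*}
contains $0$. It is closed because $Z$ is closed, and open by Lemma \ref{lemma:spread}. Hence it contains $1$, and $x\in Z$. Thus $Z=Y$ and $\mathcal{A}=\set{\id}$.

\subsubsection{Proof of Lemma \ref{lemma:spread}}

\begin{proof}
Identify a neighborhood of $\Lambda$ with a neighborhood of the zero section in $J^{1}\Lambda$, by a contactomorphism preserving coorientations. Let $N$ be a compact neighborhood of $\Lambda$ inside it.

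There are an open set $V\supset \Lambda$ and an integer $k_{0}$ such that $\varphi_{t}^{k}(V)\subset N$ for all $t$ and all $k\ge k_{0}$. Indeed, otherwise we would find $x_{i}\to x\in \Lambda$, $k_{i}\to \infty$ and $t_{i}$ with $\varphi^{k_{i}}_{t_{i}}(x_{i})\notin N$. A subsequence would give some $\psi\in \mathcal{A}$ with $\psi(x)\ne x$, contradicting $\Lambda\subset Z$.

Call a function $f$ on $\Lambda$ \emph{admissible} if $j^{1}f\subset V$. For admissible $f$ and $k\ge k_{0}$, the Legendrians:
\begin{equation*}
L^{k}_{t}=\varphi^{k}_{t}(j^{1}f)+(-f)
\end{equation*}
form a non-negative isotopy in $J^{1}\Lambda$ starting at the zero section. We have $\epsilon_{k}\to 0$, because $\varphi_{1}^{k}\to \id$ uniformly.

Let $\psi\in \mathcal{A}$ be the limit of $\varphi^{k_{i}}_{t_{i}}$. By Lemma \ref{lemma:almost}, every point of $j^{1}f$ is a limit of points of $\varphi^{k_{i}}_{t_{i}}(j^{1}f)$. Since $j^{1}f$ is compact, this gives $j^{1}f\subset \psi(j^{1}f)$. In other words:
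\begin{equation}\label{eq:invariance}
\psi^{-1}(j^{1}f)\subset j^{1}f\quad\text{for every admissible }f.
\end{equation}

The $1$-jets of admissible functions fill a neighborhood $V'$ of $\Lambda$. Let $x\in V'$, and choose an admissible $f$ with $x\in j^{1}f$. By \eqref{eq:invariance}, the point $x'=\psi^{-1}(x)$ lies on $j^{1}f$. If $x'\ne x$, then the two points lie over different points of $\Lambda$. A small perturbation of $f$ near the base point of $x'$ then produces an admissible function whose $1$-jet contains $x$ but not $x'$, contradicting \eqref{eq:invariance}. Therefore $\psi(x)=x$. As $\psi$ was arbitrary, $V'\subset Z$.
\end{proof}

\end{document}
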